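\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{secnumber}[theorem]{}
\numberwithin{equation}{theorem}

\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\bF{\mathbb{F}}
\def\bA{\mathbb{A}}
\def\cH{\mathscr{H}}
\def\cD{\mathscr{D}}
\def\cO{\mathcal{O}}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\rR}{R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\RigDA}{RigDA}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
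\newcommand{\dR}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}

\title{Picard--Fuchs equations at bad primes and wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $p$-adic radii of convergence of Picard--Fuchs equations are governed by the wild ramification of $\ell$-adic cohomology, with no hypothesis on the reduction at $p$.
For every smooth projective family over an open subset of the line, the Gauss--Manin connections and the $\ell$-adic direct images are given on a generic disc by representations of a finite $p$-group, and we prove that the two virtual representations coincide.
When the K\"unneth projectors are algebraic, for instance for curves, surfaces, abelian varieties and complete intersections, this determines all subsidiary radii in each degree.
In these cases the solutions converge on an open disc if and only if the $\ell$-adic sheaf is constant on it.
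It follows that the radii depend only on the monodromy modulo $\ell$, and that the radius of local constancy of the $\ell$-adic sheaf is independent of $\ell$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Radii of convergence and radii of local constancy}

\begin{secnumber}
Let $K$ be a complete algebraically closed valued extension of $\bQ_p$, with $|p|=p^{-1}$, and let $X$ be a non-empty open subscheme of $\bA^1_K=\Spec K[z]$.
The letter $C$ denotes a complete algebraically closed valued extension of $K$, and $\ell$ a prime different from $p$.
For $t\in X(C)$, we write $D(t,r)$ (resp. $D[t,r]$) for the open (resp. closed) disc over $C$ with center $t$ and radius $r$, and $\delta(t)\in(0,\infty]$ for the distance from $t$ to $\bA^1-X$.

A vector bundle with connection $E$ on $X$ is called \textit{trivial} on a disc if it has a basis of horizontal sections there.
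Its \textit{radius of convergence} at $t$ is
\[
R(E,t)=\sup\{r\le \delta(t) \mid E \textnormal{ is trivial on } D(t,r)\}.
\]
Over the complex numbers, this radius is $\delta(t)$ by Cauchy's theorem. Over $C$, it can be smaller.
Similarly, a lisse $\ell$-adic sheaf $V$ on $X$ has a \textit{radius of local constancy}
\[
R(V,t)=\sup\{r\le \delta(t) \mid V \textnormal{ is constant on } D(t,r)\}.
\]
\end{secnumber}

\begin{secnumber}\textbf{The Kummer and Legendre equations.}
The Taylor series of $z^{1/p}$ at $t\neq 0$ has radius of convergence $p^{-p/(p-1)}|t|$.
The reason is geometric: the cover $w^p=z$ is wildly ramified, and it does not split over any larger disc.

The periods of the elliptic curve $y^2=x(x-1)(x-z)$ satisfy
\begin{equation}\label{eq:Legendre}
z(1-z)u''+(1-2z)u'-\tfrac14 u=0.
\end{equation}
For odd $p$, the solutions converge up to the nearest singularity \cite{Dw69}, \cite[\S~4]{Ked16}.
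For $p=2$, they have radius $1/4$ at a generic unit.
They are transcendental, so no finite cover of $X$ trivializes the equation.
\end{secnumber}

\begin{secnumber}\textbf{Picard--Fuchs equations.}
Let $f:Y\to X$ be a smooth projective morphism of pure relative dimension $d$, with generic fiber $Y_\eta$ over $K(z)$.
We denote by $\cH^i=\cH^i(Y/X)$ the relative de Rham cohomology with its Gauss--Manin connection.
Where $f$ has good reduction, $\cH^i$ underlies a convergent isocrystal and is trivial on residue discs \cite{Ogu84}.

We consider the problem of determining the radii of $\cH^i$ when the reduction is bad.
For algebraic functions ($d=0$), it goes back to Dwork--Robba \cite{DR79}.
That case was related to the ramification of Berkovich curves by Baldassarri \cite{Bal12} and Kedlaya \cite{Ked16}, and solved by Bojkovi\'c--Poineau \cite{BP20} in terms of Temkin's Herbrand function \cite{Tem17}.
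For equations with infinite monodromy, we know of no earlier general description.
\end{secnumber}

\subsection{Comparison on generic discs}

\begin{secnumber}\textbf{Generic discs.}
We set $r(t)=\inf_{a\in K}|t-a|$, so that $r(t)\le\delta(t)$.
The disc $D(t,r)$ is called \textit{generic} if $0<r\le r(t)$.
The \textit{subsidiary radii} $R_1\le\dots\le R_n$ of a connection $E$ of rank $n$, at the point of the Berkovich line over $K$ defined by $t$, are
\[
R_j=\sup\{r\le r(t)\mid \dim_C\rH^0(D(t,r),E)^\nabla\ge n-j+1\}.
\]
Generic discs also determine $R(E,t)$ at every other point (Lemma \ref{l:transfer}).

A correspondence $\Gamma\in\CH^d(Y_\eta\times Y_\eta)_{\bQ}$ acts on $\cH^i$ by a horizontal endomorphism, and it acts on $\rR^if_*\bQ_\ell$.
Our first result holds for every family.
\end{secnumber}

\begin{theorem}[\S~\ref{ss:proof-main}]\label{t:main}
Let $D$ be a generic disc.

\textnormal{(i)} There is a connected finite \'etale Galois cover $D'\to D$, whose group $P$ is a $p$-group, on which every $\cH^i$ is trivial and every $\rR^if_*\bQ_\ell$ is constant.

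\textnormal{(ii)} The cover can be chosen so that, for all $\sigma\in P$ and $\Gamma\in\CH^d(Y_\eta\times Y_\eta)_{\bQ}$,
\[
\sum_i(-1)^i\Tr\bigl(\sigma\Gamma\mid \rH^0(D',\cH^i)^\nabla\bigr)
=\sum_i(-1)^i\Tr\bigl(\sigma\Gamma\mid \rH^0(D',\rR^if_*\bQ_\ell)\bigr),
\]
both sides being rational numbers.
\end{theorem}

\begin{secnumber}\textbf{Motivic pairs.}\label{sss:pairs}
Let $L\subset K$ be a number field, $\lambda$ a place of $L$ above $\ell$, and $\Gamma\in\CH^d(Y_\eta\times Y_\eta)\otimes L$.
Suppose that $\Gamma$ acts on cohomology as an idempotent, which vanishes either in all odd degrees or in all even degrees.
By comparison with Betti cohomology, this condition is the same for de Rham and $\lambda$-adic cohomology.
We call
\[
E=\Gamma\bigl(\oplus_i\cH^i\bigr),\qquad V=\Gamma\bigl(\oplus_i \rR^if_*L_\lambda\bigr)
\]
a \textit{motivic pair}.
We write $V^\circ$ for a lisse lattice in $V$ and set $\overline V=V^\circ/\lambda$.

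The pair $(\cH^i,\rR^if_*\bQ_\ell)$ is motivic whenever the $i$-th K\"unneth projector of $Y_\eta$ is algebraic.
This holds for $i\in\{0,1,2d-1,2d\}$.
It holds for all $i$ if the fibers are curves, surfaces, abelian varieties or complete intersections \cite[\S~2 and its appendix]{Kle68}.
It also holds for threefolds with $h^{2,0}=0$, whose even cohomology is algebraic.
\end{secnumber}

\begin{theorem}[\S~\ref{ss:proof-main}]\label{t:radii}
Let $(E,V)$ be a motivic pair. For every generic disc $D$,
\[
\dim\rH^0(D,E)^\nabla=\dim\rH^0(D,V)=\dim\rH^0(D,\overline V).
\]
\end{theorem}

Thus the subsidiary radii of $E$, with their multiplicities, are the breaks of the wild monodromy of $\overline V$.
For \eqref{eq:Legendre} and $p=2$, they are read off from the $3$-division points.

\begin{secnumber}
The proof has three steps.

(i) On a closed generic disc $\Delta$, connections and $\ell$-adic sheaves coming from $X$ have no higher cohomology.
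For connections, we use an argument of Robba \cite{Rob75}.

(ii) The two spaces of sections in degree $i$ are therefore the $i$-th de Rham and $\ell$-adic cohomology groups of a single rigid space, the preimage $Y_\Delta$ of $\Delta$.

(iii) By a theorem of Ayoub \cite{Ayo15}, the motive of $Y_\Delta$ is dualizable.
Its endomorphisms have rational traces, which both cohomologies compute.
\end{secnumber}

\begin{rem}
(i) Theorem \ref{t:radii} is a mixed characteristic counterpart of the equality between the $p$-adic irregularity and the Swan conductor \cite{Tsu98}.
The ramification of $\ell$-adic sheaves on $p$-adic curves was developed by Huber \cite{Hub01} and Ramero \cite{Ram05}.

(ii) Independence of $\ell$ for alternating sums of traces is due to Ochiai \cite{Och99} and Vidal \cite{Vid04} for algebraic varieties, and to Mieda \cite{Mie07} and Wu \cite{Wu26} for rigid spaces.
Step (iii) is a result of this type.
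The new point is that, over generic discs, such traces count convergent solutions.

(iii) We do not prove Theorem \ref{t:radii} for an individual $\cH^i$ whose K\"unneth projector is not known to be algebraic.
By Corollary \ref{c:Leray}, this would amount to the equality of the de Rham and $\ell$-adic Betti numbers of $Y_\Delta$.
For arbitrary families, our results are Theorem \ref{t:main} and case (b) of Theorem \ref{t:all-discs}, with its corollaries.
\end{rem}

\subsection{Application to arbitrary discs and Galois representations}

\begin{secnumber}\label{sss:flag}
A \textit{flag} in $Y$ is a chain $Y=Y_d\supset Y_{d-1}\supset\dots\supset Y_0$ of successive hyperplane sections such that $f_j:Y_j\to X$ is smooth of relative dimension $j$.
By Bertini's theorem, a flag exists after shrinking $X$.
To a flag, we attach the pair
\begin{equation}\label{eq:flag-pair}
E=\oplus_{i,j}\cH^i(Y_j/X),\qquad V=\oplus_{i,j}\rR^if_{j*}\bQ_\ell .
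\end{equation}
We define $V^\circ$ and $\overline V$ as in \ref{sss:pairs}, with $L=\bQ$.
\end{secnumber}

\begin{theorem}[\S~\ref{ss:all-discs}]\label{t:all-discs}
Let $(E,V)$ be either \textnormal{(a)} a motivic pair, or \textnormal{(b)} the pair attached to a flag.
Let $\pi:X'\to X$ be the Galois cover cut out by $\overline V$.
Then for every $t\in X(C)$,
\[
R(E,t)=R(V,t)=R(\pi_*\cO_{X'},t).
\]
In particular, $R(V,t)$ is independent of $\ell\neq p$ and of $\lambda$.
\end{theorem}

The last term is the radius of convergence of algebraic functions.
For a family over a number field and $L=\bQ$, the covers of level $2$ and $3$ therefore determine the generic radii of $E$ at all finite places.
Hence they determine Bombieri's global radius of $E$, which occurs in the theory of $G$-functions \cite[Chapter IV]{And89}.

\begin{coro}[\S~\ref{ss:consequences}]\label{c:congruence}
\textnormal{(i)} In the situation of Theorem \ref{t:all-discs}, if the monodromy group of $\overline V$ has order prime to $p$, then $R(E,t)=\delta(t)$ for all $t$.

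\textnormal{(ii)} Let $(E_1,V_1)$ and $(E_2,V_2)$ be motivic pairs on $X$ with the same $L$ and $\lambda$.
If $\overline V_1$ and $\overline V_2$ have isomorphic semisimplifications, then $E_1$ and $E_2$ have the same subsidiary radii, and $R(E_1,t)=R(E_2,t)$ for all $t$.
\end{coro}

\begin{coro}[\S~\ref{ss:consequences}]\label{c:Galois}
In the situation of Theorem \ref{t:all-discs}, suppose that $K=\mathbb{C}_p$ and that all the data, including $V^\circ$, are defined over a finite extension $K_0$ of $\bQ_p$.
If $t,t'\in X(K_0)$ satisfy $|t-t'|<R(E,t)$, then the stalks of $V^\circ$ at $t$ and $t'$ are isomorphic representations of $\Gal(\overline K_0/K_0)$.
\end{coro}

\begin{rem}
Corollary \ref{c:congruence}(i) extends to periods the principle of Dwork--Robba that tamely ramified algebraic functions converge up to the nearest singularity.
Kisin proved that the Galois representations in a $p$-adic family are locally constant \cite{Kis99}.
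Corollary \ref{c:Galois} gives a radius for this, valid for all $\ell\ne p$, in terms of a differential equation.
\end{rem}

\subsection{Organisation of the paper}

Section \ref{s:motives} collects what we need about rigid analytic motives.
In \S~\ref{s:generic}, we compute the cohomology of a family over a generic disc.
Theorems \ref{t:main} and \ref{t:radii} are proved in \S~\ref{s:comparison}.
In \S~\ref{s:applications}, we pass to arbitrary discs and give examples.

\section{Review of rigid analytic motives}\label{s:motives}

\subsection{Duality and realizations, d'apr\`es Ayoub and Vezzani}

\begin{secnumber}
For a smooth rigid space $S$ over $C$, let $\RigDA(S)$ be the symmetric monoidal category of \'etale rigid analytic motives over $S$ with rational coefficients \cite{Ayo15,AGV22}.
A smooth $S$-space $Z$ has a covariant motive $M_S(Z)$, and pullback of motives corresponds to base change of spaces.
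If $q$ is the structure morphism of $S$, then $q^*$ has a left adjoint $q_\sharp$.
It sends $M_S(Z)$ to the motive $M(Z)\in\RigDA(C)$.

We use the following known results.
Graded vector spaces carry the Koszul sign rule.
\end{secnumber}

\begin{theorem}\label{t:motives}
Let $Z$ be a smooth, quasi-compact and separated rigid space over $C$.

\textnormal{(i)} The motive $M(Z)$ is dualizable, and the unit object of $\RigDA(C)$ has endomorphism ring $\bQ$.

\textnormal{(ii)} There is a contravariant $\bQ$-linear symmetric monoidal functor $\rH_\ell$ from dualizable motives to finite-dimensional graded $\bQ_\ell$-vector spaces, such that
\[
\rH_\ell(M(Z))=\bigl(\varprojlim_n\rH^*(Z,\bZ/\ell^n)\bigr)\otimes\bQ.
\]

\textnormal{(iii)} There is a functor $\rH_{\dR}$ of the same kind to graded $C$-vector spaces.
If $Z$ is equipped with an overconvergent structure, then $\rH_{\dR}(M(Z))$ is its overconvergent de Rham cohomology.

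The identifications in \textnormal{(ii)} and \textnormal{(iii)} are functorial and respect the K\"unneth maps.
\end{theorem}

Assertion (i) follows from Ayoub's generation and cancellation theorems \cite[\S~2.5]{Ayo15}; see also \cite{Ayo20}.
For (ii), and for the comparison of motives with and without transfers, see \cite[Theorem 2.1 and \S~3]{BV21}.
For (iii), see \cite{Vez18} and \cite[\S~4]{LBV23}.
We abbreviate $\rH_\ell(M(Z))$ to $\rH_\ell(Z)$, and likewise for $\rH_{\dR}$.

\begin{coro}\label{c:trace}
For $e\in\End(M(Z))$, the alternating traces of $e$ on $\rH_\ell(Z)$ and on $\rH_{\dR}(Z)$ are the same rational number.
\end{coro}
\begin{proof}
The categorical trace of $e$ is an endomorphism of the unit object, hence a rational number.
Symmetric monoidal functors preserve it, and the categorical trace in graded vector spaces is the alternating trace.
\end{proof}

\subsection{Algebraic correspondences}

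\begin{lemma}\label{l:correspondence}
Let $S$ be a smooth affinoid over $C$ with a homomorphism of $K$-algebras $K(z)\to\cO(S)$, and let $x\in S(C)$.
Let $Y_S\to S$ be the analytification of $Y_\eta\otimes_{K(z)}\cO(S)$, with fiber $Y_x$.
For $\Gamma\in\CH^d(Y_\eta\times Y_\eta)_\bQ$, there exists $\Gamma_S\in\End(M(Y_S))$ with the following property.
For $\rH\in\{\rH_\ell,\rH_{\dR}\}$, the restriction map $\rH(Y_S)\to\rH(Y_x)$ intertwines $\Gamma_S$ with the usual action of the correspondence $\Gamma_x$.
\end{lemma}
\begin{proof}
Chow motives over a field $k$ embed in the category $\DA(k)$ of algebraic motives with rational coefficients, compatibly with tensor products and field extensions \cite{CD19}.
We thus regard $\Gamma$ as an endomorphism of the motive of $Y_\eta$.
Base change to $\cO(S)$, followed by analytification \cite[\S~1]{BV21}, gives an endomorphism $\gamma$ of $M_S(Y_S)$.
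We set $\Gamma_S=q_\sharp(\gamma)$.

Applying $x^*$ to the unit $\mathrm{id}\to q^*q_\sharp$ gives a natural transformation $x^*\to q_\sharp$.
Its value on $M_S(Y_S)$ is the map $M(Y_x)\to M(Y_S)$ induced by the inclusion.
This map therefore intertwines $x^*\gamma$, which is the analytification of $\Gamma_x$, with $\Gamma_S$.

It remains to identify the action of $x^*\gamma$.
The restriction of $\rH$ to Chow motives over $C$ is a Weil cohomology \cite[\S~4.2.5]{And04}.
By the algebraic-analytic comparison theorems, its underlying functor to graded algebras is the usual one.
In dimension $d$, its trace maps differ from the usual ones by a factor $c^d$, where $c$ is a constant.
Indeed, the class of a point of $\mathbb{P}^d$ is the $d$-th power of the hyperplane class, and every projective variety of dimension $d$ is finite over $\mathbb{P}^d$.
By resolution of singularities, $\Gamma_x$ acts as a linear combination of maps $a_*b^*$, where $a,b:Z\to Y_x$ and $Z$ is smooth projective of dimension $d$.
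Since $a_*$ is the transpose of $a^*$, the factor $c^d$ cancels.
\end{proof}

\section{Cohomology of generic discs}\label{s:generic}

In this section, we fix $t\in X(C)$ and $r\in|C^\times|$ with $r<r(t)$, and we set $\Delta=D[t,r]$.
For an $X$-scheme $Z$ of finite type, $Z_\Delta$ denotes the preimage of $\Delta$ in $Z_C^{\an}$.

\subsection{Differential modules, d'apr\`es Robba}

\begin{secnumber}
For $0<s<r(t)$, let $A_s$ be the Banach algebra of series $\sum c_j(z-t)^j$ with $c_j\in C$ and $|c_j|s^j\to0$.
Its norm $\max_j|c_j|s^j$ is multiplicative.
We set $A^\dagger=\bigcup_{r<s<r(t)}A_s$.

Let $F$ be the completion of $K(z)$ for the absolute value $|a|=|a(t)|$.
For $b\in K$, we have $|t-b|>s$, so $z-b$ is a unit of $A_s$ of norm $|t-b|$.
As $K$ is algebraically closed, we obtain isometric embeddings $F\subset A_s$, compatible as $s$ varies.
The derivation $\partial=d/dz$ extends to $F$, and
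\begin{equation}\label{eq:Taylor}
|a^{(j)}/j!|\le |a|\,s^{-j},\qquad a\in F.
\end{equation}

We equip the ring of differential operators $\cD=F[\partial]$ with the norm
\[
\Bigl\|\sum_j a_j\partial^j\Bigr\|_s=\max_j|j!\,a_j|\,s^{-j}.
\]
This norm bounds the operator norm on $A_s$.
By \eqref{eq:Taylor}, left multiplication by $\partial$ is continuous, so the closure of a left ideal is a left ideal.
Let $\Lambda\mapsto\Lambda^*$ be the formal adjoint.
The formula
\[
(a\partial^j)^*=(-1)^j\sum_{i\le j} j!\,\frac{a^{(j-i)}}{(j-i)!}\,\frac{\partial^i}{i!}
\]
and \eqref{eq:Taylor} give $\|\Lambda^*\|_s\le\|\Lambda\|_s$.

The next two statements are essentially due to Robba \cite{Rob75}.
We include proofs, which apply to every $t\notin K$.
\end{secnumber}

\begin{lemma}\label{l:dichotomy}
Let $\Lambda\in\cD$ be monic of order $n$, with $\cD/\cD\Lambda$ simple.
Then $\cD\Lambda$ is dense in $\cD$ for $\|\cdot\|_s$, or every solution of $\Lambda$ in $C[[z-t]]$ converges on $D(t,s)$.
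\end{lemma}
\begin{proof}
If the maximal left ideal $\cD\Lambda$ is not dense, it is closed.
The quotient seminorm on $\cD/\cD\Lambda$ is then a norm.
Since $F$ is complete, it is equivalent to the supremum norm in the basis $1,\partial,\dots,\partial^{n-1}$.
Writing $\partial^j\equiv\sum_{i<n}g_{ji}\partial^i$ modulo $\cD\Lambda$, we get $|g_{ji}|\le c\,|j!|\,s^{-j}$ for a constant $c$.
A formal solution $u$ satisfies $u^{(j)}(t)=\sum_{i<n} g_{ji}(t)u^{(i)}(t)$.
Hence $|u^{(j)}(t)/j!|\,s^j$ is bounded.
\end{proof}

\begin{prop}\label{p:Robba}
For every finite-dimensional differential module $N$ over $F$, the derivation of $N\otimes_FA^\dagger$ is surjective.
Consequently, $\dim_C(N\otimes_FA^\dagger)^\nabla$ is additive in short exact sequences.
\end{prop}
\begin{proof}
By the snake lemma, we may assume that $N$ is simple.
We write its dual as $\cD/\cD\Lambda$ with $\Lambda$ monic, so that $N\simeq\cD/\cD\Lambda^*$.
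The horizontal sections of $N$ (resp. of its dual) correspond to the solutions of $\Lambda$ (resp. $\Lambda^*$).
The cokernel of the derivation of $N\otimes A^\dagger$ is the cokernel of $\Lambda$ on $A^\dagger$.

Suppose first that, for some $s\in(r,r(t))$, all formal solutions of $\Lambda$, or all those of $\Lambda^*$, converge on $D(t,s)$.
Their Wronskian is a non-zero solution of a first order equation without singularities, so it has no zero.
Then $N$ and its dual are trivial over $A^\dagger$, and we conclude because $\partial$ is surjective on $A^\dagger$.

Otherwise, let $s\in(r,r(t))$.
Lemma \ref{l:dichotomy} gives $Q\in\cD$ with $\|Q\Lambda^*-1\|_s<1$.
Taking adjoints, we get $\|\Lambda Q^*-1\|_s<1$, so $\Lambda Q^*$ is invertible on $A_s$.
Thus $\Lambda$ is surjective on each $A_s$, hence on $A^\dagger$.
\end{proof}

\begin{prop}\label{p:dR-Leray}
Let $Z\to X$ be smooth and projective. Then $\rH^i_{\dR}(Z_\Delta)=(\cH^i(Z/X)\otimes A^\dagger)^\nabla$.
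\end{prop}
\begin{proof}
For $s\in|C^\times|$ with $r<s<r(t)$, let $Z_s$ be the preimage of $D[t,s]$.
These spaces define an overconvergent structure on $Z_\Delta$, so $\rH^i_{\dR}(Z_\Delta)=\varinjlim_s\rH^i(Z_s,\Omega^\bullet_Z)$.
By GAGA over $A_s$ and flat base change, $\rH^i(Z_s,\Omega^\bullet_{Z/X})=\cH^i(Z/X)\otimes A_s$.
The boundary maps of the sequence
\[
0\to dz\wedge\Omega^{\bullet-1}_{Z/X}\to\Omega^\bullet_Z\to\Omega^\bullet_{Z/X}\to0
\]
are the Gauss--Manin connections \cite{KO68}.
After passing to the limit over $s$, they are surjective by Proposition \ref{p:Robba}.
The long exact sequence gives the result.
\end{proof}

\subsection{\'Etale sheaves}

\begin{secnumber}
A \textit{sheet} over $\Delta$ is a connected component of $X'_\Delta$, for some finite \'etale cover $X'\to X$.
It is a smooth affinoid curve over $C$, so its cohomology with coefficients in $\bZ/\ell^n$ is finite and vanishes in degrees $\ge2$ \cite[\S\S~3 and 6]{Ber96}.

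Sheets are in fact discs \cite[\S~2.2]{PP15}.
We only need the following statement, which can be deduced from the preceding results.
\end{secnumber}

\begin{lemma}\label{l:sheets}
Let $X'\to X$ be a finite \'etale cover.

\textnormal{(i)} For $s>r$ close to $r$, the map $\pi_0(X'_\Delta)\to\pi_0(X'_{D[t,s]})$ is bijective.

\textnormal{(ii)} For every prime $\ell\neq p$ and every $j>0$, we have $\rH^j(X'_\Delta,\bZ/\ell)=0$.
\end{lemma}
\begin{proof}
Let $c$ and $c'$ be the cardinalities of the source and the target in (i), for $s$ close to $r$.
Each component of $X'_{D[t,s]}$ maps onto $D[t,s]$, so the map is surjective and $c'\le c$.
By Proposition \ref{p:dR-Leray}, $\rH_{\dR}(X'_\Delta)$ is concentrated in degree $0$ and has dimension $c'$.
Each of the $c$ sheets has a $C$-point, so its motive contains the unit object as a direct summand.
Hence $c'\ge c$, which proves (i).

Corollary \ref{c:trace}, applied to the identity, now gives $c-\dim\rH^1_\ell(X'_\Delta)=c$.
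The torsion-free module $\rH^1(X'_\Delta,\bZ_\ell)$ is therefore zero.
Since $\rH^2(X'_\Delta,\bZ_\ell)=0$, assertion (ii) follows.
\end{proof}

\begin{prop}\label{p:etale}
\textnormal{(i)} If $X'\to X$ is Galois, the stabilizer of a sheet $S\subset X'_\Delta$ is a $p$-group.

\textnormal{(ii)} If $\mathscr{G}$ is a finite locally constant sheaf of $\bZ/\ell^n$-modules on $X$, then $\rH^j(\Delta,\mathscr{G})=0$ for $j>0$.

\textnormal{(iii)} If a lisse $\lambda$-adic lattice on $X$ is constant modulo $\lambda$ on a sheet, then it is constant on that sheet.
\end{prop}
\begin{proof}
(i) Suppose that the stabilizer contains a subgroup $G$ of prime order $\ell'\neq p$.
Then $S\to S/G$ is a connected $\bZ/\ell'$-torsor over a sheet of $X'/G$.
This contradicts Lemma \ref{l:sheets}(ii) for $\ell'$.

(ii) Take a sheet $S$ of a Galois cover on which $\mathscr{G}$ is constant, and let $P$ be its stabilizer.
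By (i), we have $\rH^j(\Delta,\mathscr{G})=\rH^j(S,\mathscr{G})^P$.
This vanishes for $j>0$ by Lemma \ref{l:sheets}(ii).

(iii) The monodromy group on the sheet is a pro-$\ell$ group with no quotient $\bZ/\ell$, hence is trivial.
\end{proof}

By Lemma \ref{l:sheets}(i), a sheet $S$ is the part over $\Delta$ of a component $S_s$ of $X'_{D[t,s]}$.
For a connection $E$ on $X$, we set $\rH^0(S^\dagger,E)^\nabla=\varinjlim_s\rH^0(S_s,E)^\nabla$.
This space injects into any fiber of $E$ on $S$.
We say that $E$ is \textit{trivial on $S^\dagger$} if its dimension is the rank of $E$.

\begin{coro}\label{c:Leray}
Let $S$ be a sheet over $\Delta$ and $Y_S=Y_\Delta\times_\Delta S$. Then
\[
\rH^i_{\dR}(Y_S)=\rH^0(S^\dagger,\cH^i)^\nabla,\qquad \rH^i_\ell(Y_S)=\rH^0(S,\rR^if_*\bQ_\ell).
\]
For $x\in S(C)$, restriction to the fiber $Y_x$ is evaluation at $x$ in both cases, and is injective.
\end{coro}
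\begin{proof}
Let $S\subset X'_\Delta$ and let $g:Z=Y\times_XX'\to X$ be the projection.
Then $Y_S$ is open and closed in $Z_\Delta$.
The first formula is the corresponding direct factor of Proposition \ref{p:dR-Leray}.

Proper direct images of torsion sheaves commute with analytification \cite[\S~3.7]{Hub96}.
By Proposition \ref{p:etale}(ii), the Leray spectral sequence gives
\[
\rH^i(Z_\Delta,\bZ/\ell^n)=\rH^0(\Delta,\rR^ig_*\bZ/\ell^n)=\rH^0(X'_\Delta,\rR^if_*\bZ/\ell^n).
\]
We take the factor defined by $S$ and pass to the limit over $n$.
The last assertion follows from these constructions and the connectedness of $S$ and $S_s$.
\end{proof}

\section{Comparison of local monodromy representations}\label{s:comparison}

\subsection{A trace formula}
We keep the notation of \S~\ref{s:generic}.

\begin{prop}\label{p:trace}
Let $S$ be a sheet of a Galois cover $X'\to X$, and let $\sigma\in\Gal(X'/X)$ stabilize $S$.
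For $\Gamma\in\CH^d(Y_\eta\times Y_\eta)_\bQ$, we have an equality of rational numbers
\[
\sum_i(-1)^i\Tr\bigl(\sigma\Gamma\mid \rH^0(S^\dagger,\cH^i)^\nabla\bigr)
=\sum_i(-1)^i\Tr\bigl(\sigma\Gamma\mid \rH^0(S,\rR^if_*\bQ_\ell)\bigr).
\]
\end{prop}
\begin{proof}
We have $K(z)\subset\cO(\Delta)\subset\cO(S)$, so Lemma \ref{l:correspondence} gives an endomorphism $\Gamma_S$ of $M(Y_S)$.
By Corollary \ref{c:Leray}, the two cohomologies of $Y_S$ are the spaces in the statement, and they inject into the cohomologies of a fiber.
Hence $\Gamma_S$ acts on them as $\Gamma$ does.
The element $\sigma$ acts on $Y_S$ through $S$ and respects the overconvergent structure.
We conclude by applying Corollary \ref{c:trace} to the composite of $\sigma$ and $\Gamma_S$.
\end{proof}

\subsection{Hyperplane sections}

\begin{prop}\label{p:flag}
Let $(E,V)$ be the pair \eqref{eq:flag-pair} attached to a flag, and let $S$ be a sheet of a Galois cover of $X$.
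Then $E$ is trivial on $S^\dagger$ if and only if $V$ is constant on $S$.
\end{prop}
\begin{proof}
Let $b_{ij}$ be the common rank of $\cH^i(Y_j/X)$ and $\rR^if_{j*}\bQ_\ell$.
We define non-negative integers
\[
\alpha_{ij}=b_{ij}-\dim\rH^0(S^\dagger,\cH^i(Y_j/X))^\nabla,\qquad
\beta_{ij}=b_{ij}-\dim\rH^0(S,\rR^if_{j*}\bQ_\ell).
\]
Proposition \ref{p:trace}, applied to $Y_j$ and the identity, gives
\begin{equation}\label{eq:defect}
\sum_i(-1)^i\alpha_{ij}=\sum_i(-1)^i\beta_{ij}.
\end{equation}

Suppose that all $\beta_{ij}$ vanish.
We show by induction on $j$ that $\alpha_{ij}=0$ for all $i$.
For $i<j$, the weak Lefschetz theorem embeds $\cH^i(Y_j/X)$ horizontally in $\cH^i(Y_{j-1}/X)$.
A subconnection of a trivial connection on a connected space is trivial, so $\alpha_{ij}=0$.
Poincar\'e duality gives the same for $i>j$.
Then \eqref{eq:defect} gives $\alpha_{jj}=0$.
This argument includes the case $j=0$.
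The converse is proved in the same way, with $\alpha$ and $\beta$ exchanged.
\end{proof}

\subsection{Passage to open generic discs}\label{ss:proof-main}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $D=D(t,r_0)$.
A generic disc contains no point of $K$, so we may shrink $X$ and assume that $Y$ has a flag.
Let $(E,V)$ be the attached pair, $X'\to X$ the Galois cover cut out by $\overline V$, and $t'\in X'(C)$ a point above $t$.

For $r\in|C^\times|$ with $r<r_0$, let $S(r)$ be the sheet over $D[t,r]$ containing $t'$.
Its stabilizer is a $p$-group by Proposition \ref{p:etale}(i).
The stabilizer increases with $r$, so it equals a fixed group $P$ for $r$ close to $r_0$.
The union $D'$ of the $S(r)$ is then a connected finite \'etale Galois cover of $D$ with group $P$.

By Proposition \ref{p:etale}(iii), $V$ is constant on each $S(r)$.
By Proposition \ref{p:flag}, $E$ is trivial on each $S(r)^\dagger$.
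Sections with a given value at $t'$ are unique, so they glue to sections over $D'$.
This proves (i).
For $r$ close to $r_0$, restriction from $D'$ to $S(r)$ is an isomorphism on both spaces of sections, and it commutes with $P$ and $\Gamma$.
Thus (ii) follows from Proposition \ref{p:trace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:radii}]
By linearity, Theorem \ref{t:main}(ii) holds for correspondences with coefficients in $L$, as an equality in $L$.
We apply it to the idempotent $\Gamma$ defining $(E,V)$.
All non-zero terms carry the same sign.
Hence the representations of $P$ on $\rH^0(D',E)^\nabla$ and $\rH^0(D',V)$ have the same character.
Their invariants are $\rH^0(D,E)^\nabla$ and $\rH^0(D,V)$, which gives the first equality.
The second holds because $P$ has order prime to $\ell$, so that taking invariants commutes with reduction modulo $\lambda$.
\end{proof}

\section{Application to radii of convergence and local constancy}\label{s:applications}

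\subsection{Arbitrary discs}\label{ss:all-discs}

\begin{secnumber}
Let $t\in X(C)$ and $0<r\le\delta(t)$.
For $0<s<r$, we choose a complete algebraically closed extension $C_s$ of $C$ and a point $t_s\in C_s$ such that $|t_s-a|=\max(s,|t-a|)$ for all $a\in C$.
Then $D(t_s,s)$ is a generic disc, and it lies in the base change of $D(t,r)$.
We recall Dwork's transfer theorem \cite[Theorem 9.6.1]{Ked10} in the form we need.
\end{secnumber}

\begin{lemma}\label{l:transfer}
A connection on $X$ is trivial on $D(t,r)$ if and only if it is trivial on $D(t_s,s)$ for every $s<r$.
\end{lemma}
\begin{proof}
One implication is given by restriction.
For the other, we choose a basis over the principal ideal domain $\cO(X)$.
A fundamental matrix $U$ satisfies $U^{(j)}=G_jU$, where $G_j$ has entries in $\cO(X)$.
The fundamental matrix normalized at a point $x$ is $\sum_jG_j(x)(z-x)^j/j!$.
Now $|G_j(t_s)|$ is the supremum norm of $G_j$ on $D[t,s]$, so $|G_j(t)|\le|G_j(t_s)|$.
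Convergence on $D(t_s,s)$ therefore implies convergence on $D(t,s)$.
\end{proof}

\begin{lemma}\label{l:algebraic}
Let $V$ be a lisse $L_\lambda$-sheaf on $X$, and let $\pi:X'\to X$ be the Galois cover cut out by $\overline V$.
Then $V$ is constant on an open disc $D\subset X_C^{\an}$ if and only if the connection $\pi_*\cO_{X'}$ is trivial on $D$.
\end{lemma}
\begin{proof}
The horizontal sections of $\pi_*\cO_{X'}$ on $D$ are the locally constant functions on $\pi^{-1}(D)$.
The connection is thus trivial exactly when $\pi$ splits over $D$, that is, when $\overline V$ is constant on $D$.
In that case, $V$ has pro-$\ell$ monodromy on each closed subdisc.
By Kummer theory, a closed disc has no non-trivial $\bZ/\ell$-torsor, since its Picard group is zero and its group of units is $\ell$-divisible.
Hence $V$ is constant on $D$.
The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all-discs}]
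Lemma \ref{l:algebraic} gives $R(V,t)=R(\pi_*\cO_{X'},t)$.
On a generic disc, $E$ is trivial if and only if $V$ is constant.
In case (a), this follows from Theorem \ref{t:radii}, since $E$ and $V$ have the same rank.
In case (b), it follows from Proposition \ref{p:flag}, applied to the closed subdiscs.
Thus $E$ and $\pi_*\cO_{X'}$ are trivial on the same generic discs, over every extension of $K$.
By Lemma \ref{l:transfer}, they are trivial on the same open discs.
\end{proof}

\subsection{Congruences and Galois representations}\label{ss:consequences}

\begin{proof}[Proof of Corollary \ref{c:congruence}]
(i) By Proposition \ref{p:etale}(i), the cover $\pi$ splits over every generic disc.
We conclude by Lemma \ref{l:transfer} and Theorem \ref{t:all-discs}.

(ii) On a generic disc, $\overline V_1\oplus\overline V_2$ has a $p$-group as monodromy group.
The restrictions of $\overline V_1$ and $\overline V_2$ are therefore semisimple, hence isomorphic.
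We conclude by Theorem \ref{t:radii} and Lemma \ref{l:transfer}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Galois}]
Choose $r$ with $|t-t'|<r<R(E,t)$.
The disc $D=D(t,r)$ is defined over $K_0$, so $\Gal(\overline K_0/K_0)$ acts on $\rH^0(D,V^\circ)$.
The evaluation maps at $t$ and $t'$ are equivariant.
Both are isomorphisms, because $V^\circ$ is constant on $D$ by Theorem \ref{t:all-discs}.
\end{proof}

\subsection{Examples}

\begin{secnumber}\textbf{Hyperelliptic curves.}
Let $p$ be odd, and let $Q\in\cO(X)[x]$ have degree $n\ge3$, with invertible leading coefficient and discriminant.
Consider the family of smooth projective curves $y^2=Q(x)$.
In the Grothendieck group, $\rR^1f_*\bF_2$ is the permutation sheaf on the roots of $Q$ minus $\epsilon$ copies of $\bF_2$, where $\epsilon=1$ for odd $n$ and $\epsilon=2$ for even $n$.
If the curve $Q=0$ has $m$ connected components over a generic disc $D$, then Theorem \ref{t:radii} gives
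\[
\dim\rH^0(D,\cH^1)^\nabla=m-\epsilon.
\]
By Lemma \ref{l:transfer}, the Picard--Fuchs equation is trivial on an open disc of $X$ exactly when all the roots of $Q$ are analytic on it.
\end{secnumber}

\begin{secnumber}\textbf{Elliptic curves with a point of order $6$.}
For such a family, the monodromy group modulo $2$ is a $2$-group, and the monodromy group modulo $3$ is a $3$-group.
Corollary \ref{c:congruence}(i) gives $R(\cH^1,t)=\delta(t)$ for all $t$ and all primes $p$, including $2$ and $3$.
\end{secnumber}

\begin{secnumber}\textbf{The Legendre family at $p=2$.}
The comparison also computes ramification from the differential equation.
Let $t$ be a unit whose residue is transcendental over the residue field of $K$, so that $r(t)=1$.
In the monic form of \eqref{eq:Legendre}, the coefficients of $u'$ and $u$ have absolute values $1$ and $4$ at $t$.
By the theorem of Young \cite{You92}, \cite[Theorem 6.5.3]{Ked10}, both subsidiary radii equal $1/4$.
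Hence, for every odd prime $\ell$, the $\ell$-torsion of the Legendre curve is constant on $D(t,1/4)$, and it has no non-zero section on $D(t,r)$ for $1/4<r\le1$.
\end{secnumber}

\end{document}
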